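\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathscr X}
\newcommand{\En}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\Var}{\mathrm{Var}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Hadamard spaces and the rank metric]{Expanders with respect to Hadamard spaces and the rank metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One sequence of $3$-regular graphs is shown to be an expander with respect to every Hadamard space, except possibly for spaces that contain almost isometric copies of the square root of the rank metric in all dimensions and over all finite fields. The same graphs are optimal for every Hadamard space without exception: their Poincar\'e constants are either bounded or of order $\log n$, and in the second case no $3$-regular graphs do better. A Hadamard space without expanders would also contain the square root of Shannon's information distance in its powers, and would give every finitely generated residually finite group a proper action on a Hadamard space. Whether such a space exists is left open.
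\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a regular graph on a finite set $V$, with normalized adjacency matrix $(a_{uv})$. Multiple edges and loops are allowed, and a loop adds $1$ to the degree. For a metric space $(X,d)$ and $f:V\to X$ write
$$
\En(f)=\frac1{|V|^2}\sum_{u,v\in V}d(f(u),f(v))^2,\qquad \En_G(f)=\frac1{|V|}\sum_{u,v\in V}a_{uv}\,d(f(u),f(v))^2 .
$$
The Poincar\'e constant $\gamma(G,X)$ is the least $\gamma\in[1,\infty]$ such that $\En(f)\le\gamma\En_G(f)$ for every $f$. When $X=\mathbb R$ this is the reciprocal of the spectral gap, truncated from below at $1$. For a class $\X$ of spaces put $\gamma(G,\X)=\sup_{X\in\X}\gamma(G,X)$. Graphs $G_n$ of bounded degree and size tending to infinity form an \emph{expander with respect to $X$} if $\sup_n\gamma(G_n,X)<\infty$. Such graphs do not embed coarsely into $X$ \cite{Gro03}.

The basic problem of the subject is to determine which spaces admit an expander. Lafforgue \cite{Laf08} and Mendel and Naor \cite{MN14} proved that uniformly convex Banach spaces do, and Lafforgue \cite{Laf09} extended this to Banach spaces that do not contain all the spaces $\ell_1^r$ almost isometrically. It was conjectured in \cite{MN14} that $\ell_1^r$ can be replaced here by $\ell_\infty^r$, but the recent construction of a coarsely universal space of finite cotype \cite{Univ} rules this out.

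\subsection{Hadamard spaces}
A Hadamard space is a complete CAT(0) space. These spaces are the main nonlinear counterpart of uniformly convex Banach spaces, and it is a well-known open question whether each of them admits an expander; see \cite{MN15,EMN19}. Every classical expander works when the singularities of the space are mild in a suitable sense \cite{IN05,NS11}. On the other hand, Gromov and Kondo \cite{Gro03,Kon12} found Hadamard spaces that contain classical expanders. Mendel and Naor \cite{MN15} constructed a Hadamard space that admits an expander although random regular graphs are not expanders with respect to it. Eskenazis, Mendel and Naor \cite{EMN19} proved a Poincar\'e inequality that obstructs coarse embeddings into all Hadamard spaces, but its graphs have unbounded degree.

Our first result is a criterion of the same form as Lafforgue's, in which the excluded configurations are spaces of matrices. For a finite field $\F$ and $r\in\N$, let $\mathsf R_r(\F)$ be the set of $r\times r$ matrices over $\F$ with the metric $\sqrt{\operatorname{rank}(M-M')}$. As usual, the distortion of an embedding is measured up to rescaling.

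\begin{theorem}[Existence of expanders]\label{thm:rank}
There are $3$-regular graphs $\{G_n\}_{n=1}^\infty$, where $G_n$ has $n$ vertices and can be constructed deterministically in time $n^{O(1)}$, with the following property. For every finite field $\F$, every $r\in\N$ and every $\e>0$ there is $C(\F,r,\e)<\infty$ such that if $\mathsf R_r(\F)$ does not embed with distortion at most $1+\e$ into a Hadamard space $X$, then
$$
\sup_{n\in\N}\gamma(G_n,X)\le C(\F,r,\e).
$$
\end{theorem}

The hypothesis is that $X$ omits a single finite metric space from the list, up to an arbitrarily small tolerance. Nothing is assumed about the dimension of $X$, its local compactness, or its embeddability into a Banach space.

\subsection{A dichotomy}
The graphs of Theorem~\ref{thm:rank} are in fact best possible for all Hadamard spaces simultaneously. Throughout, $c=10^{-5}$, and $\lesssim$ denotes inequality up to a universal factor.

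\begin{theorem}[Optimality]\label{thm:dich}
The graphs $G_n$ satisfy $\gamma(G_n,X)\lesssim\log n$ for every Hadamard space $X$ and every $n\ge2$. Moreover, for every class $\X$ of Hadamard spaces exactly one of the following holds.
\begin{itemize}
\item[(I)] $\sup_n\gamma(G_n,\X)<\infty$.
\item[(II)] For every $d\ge2$, every $d$-regular graph $H$ with $m$ vertices satisfies
\begin{equation}\label{eq:II}
\gamma(H,\X)\ge c\,\frac{\log m}{\log d}.
\end{equation}
\end{itemize}
\end{theorem}

Thus $\{G_n\}$ is an expander with respect to every Hadamard space that admits any expander. The smallest Poincar\'e constant of an $n$-vertex $3$-regular graph is either bounded or of order exactly $\log n$, with no intermediate rate.

Alternative (II) has further strong consequences, and the failure of any of them is a sufficient condition for (I). Let $\widetilde\X$ be the class of finite $\ell_2$-products of rescaled members of $\X$. The letter $\mathsf H$ denotes Shannon entropy.

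\begin{theorem}[Entropy]\label{thm:entropy}
Suppose that $\X$ satisfies {\rm(II)}. For all finitely valued random variables $\xi_1,\dots,\xi_m$ on a common probability space and every $\e>0$, some member of $\widetilde\X$ contains points $x_1,\dots,x_m$ such that for all $i,j$,
$$
\mathsf H(\xi_i|\xi_j)-\e\le d(x_i,x_j)^2\le\Big(\sqrt{\mathsf H(\xi_i|\xi_j)}+\sqrt{\mathsf H(\xi_j|\xi_i)}\Big)^2+\e .
$$
\end{theorem}

In particular, the square root of the information distance $\mathsf H(\xi|\eta)+\mathsf H(\eta|\xi)$ then embeds with distortion arbitrarily close to $2$.

\begin{theorem}[Proper actions]\label{thm:groups}
Either $\{G_n\}$ is an expander with respect to all Hadamard spaces, with a universal constant, or every finitely generated residually finite group has a metrically proper isometric action on a Hadamard space.
\end{theorem}

We do \emph{not} decide whether (II) ever occurs, so the question whether all Hadamard spaces admit expanders remains open. The spaces $\mathsf R_r(\F)$ embed isometrically into Euclidean buildings, so the exception in Theorem~\ref{thm:rank} is not empty. An expander with respect to any one exceptional space would be an expander with respect to the rank metric, uniformly over all dimensions and all finite fields.

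\subsection{The strategy}
The zigzag iteration of Reingold, Vadhan and Wigderson \cite{RVW}, in the nonlinear form of \cite{MN14}, needs a spectral calculus inequality and a base graph. The calculus inequality is known for Hadamard spaces \cite{MN13}, and the difficulty is the base graph. We first observe that the iteration runs as soon as one graph violates \eqref{eq:II}.

Products of large complete graphs miss this threshold by only a constant factor, because variance in a Hadamard space is subadditive over independent coordinates. Subadditivity holds with constant exactly $1$. Hence any fixed saving that is obtained by averaging over several coordinate systems can be compounded until the threshold is crossed. If there is no saving, then many quadrilateral inequalities are nearly equalities at once, and this forces the rank metric to appear.

Playing sub-multiplicativity against a rigid equality case is a classical method in the theory of type; we follow its use by Bourgain, Milman and Wolfson \cite{BMW}. The proof of subadditivity is modeled on Enflo's roundness argument \cite{Enf}, and the degree reduction in Section~\ref{sec:iter} is adapted from \cite[Section~4]{MN14}.

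\section{Preliminary results on variance and graph operations}\label{sec:prelim}

\subsection{Conditional variance}
We use the following standard facts \cite{BH,Stu}. Rescalings, $\ell_2$-products and pointed ultralimits of Hadamard spaces are Hadamard spaces. A finitely valued random point $Z$ of a Hadamard space $X$ has a barycenter $b(Z)$, and
\begin{equation}\label{eq:bar}
\forall\,z\in X,\qquad \E\, d(Z,z)^2\ge\E\, d(Z,b(Z))^2+d(b(Z),z)^2 .
\end{equation}
The distances $d_{ij}$ between any four points satisfy Reshetnyak's inequality
\begin{equation}\label{eq:quad}
d_{13}^2+d_{24}^2\le d_{12}^2+d_{34}^2+2d_{23}d_{41}\le d_{12}^2+d_{23}^2+d_{34}^2+d_{41}^2 .
\end{equation}
Write $\Var(Z)=\E\,d(Z,b(Z))^2$. If $Z,Z'$ are independent then \eqref{eq:bar} gives
\begin{equation}\label{eq:indep}
\E\,d(Z,Z')^2\ge\Var(Z)+\E\,d(b(Z),Z')^2\ge\Var(Z)+\Var(Z').
\end{equation}

Finite sets always carry the uniform probability measure. The maps $\Omega\to X$ form a Hadamard space with $d(f,g)^2=\E\,d(f(\omega),g(\omega))^2$. By \eqref{eq:indep} and the triangle inequality,
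\begin{equation}\label{eq:24}
2\Var(f)\le\En(f)\le4\Var(f).
\end{equation}
For a partition $\cP$ of $\Omega$, let $f_\cP$ be the map that equals on each cell the barycenter of $f$ on that cell, and put $\Var_\cP(f)=d(f,f_\cP)^2$. Then $\sqrt{\Var_\cP(f)}$ is the distance from $f$ to the maps that are constant on the cells, so it is a $1$-Lipschitz function of $f$. If $\cP$ refines $\cR$ then \eqref{eq:bar} gives
\begin{equation}\label{eq:pyth}
d(f_\cP,f_\cR)^2\le\Var_\cR(f)-\Var_\cP(f).
\end{equation}

Say that $\cP$ and $\cQ$ are \emph{complementary in $\cR$} if they refine $\cR$ and, inside each cell of $\cR$, every cell of $\cP$ meets every cell of $\cQ$ in exactly one point.

\begin{lemma}[Subadditivity with a remainder]\label{lem:sub}
If $\cP,\cQ$ are complementary in $\cR$ then
$$
\Var_\cR(f)+\Big(\sqrt{\Var_\cR(f_\cP)}-\sqrt{\Var_\cQ(f)}\Big)^2\le\Var_\cP(f)+\Var_\cQ(f).
$$
\end{lemma}

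\begin{proof}
Put $g=f_\cP$, $h=f_\cQ$ and $z=g_\cR$. On each cell of $\cR$ the maps $g,h$ are independent, so $d(g,h)^2\ge d(g,z)^2+d(z,h)^2$ by \eqref{eq:indep}. By \eqref{eq:quad},
$$
d(f,z)^2+d(g,h)^2\le d(f,g)^2+d(z,h)^2+2d(g,z)d(f,h).
$$
Hence $\Var_\cR(f)\le d(f,z)^2\le d(f,g)^2+d(f,h)^2-(d(g,z)-d(f,h))^2$.
\end{proof}

\subsection{Graph operations}
From now on a class $\X$ of Hadamard spaces is fixed, and we write $\gamma(G)=\gamma(G,\X)$. If $G$ is $d$-regular and $D\ge d$, the \emph{completion of $G$ to degree $D$} repeats each edge $\lfloor D/d\rfloor$ times and adds loops. This decreases $\En_G$ by a factor of at most $2$. The union of $k$ graphs of equal degree on the same vertices has Poincar\'e constant at most $k$ times that of any one of them.

If $G$ is $d$-regular with normalized adjacency matrix $A$, let $G^{(t)}$ be the $(2d)^t$-regular graph with normalized adjacency matrix $((I+A)/2)^t$. The next lemma is the spectral calculus of \cite{MN13,MN14}. We include a proof of the form that we use.

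\begin{lemma}[Powers]\label{lem:calc}
We have $\sqrt{\gamma(G^{(t)})}\le2+\sqrt{12\gamma(G)/t}$. In particular, $\gamma(G^{(t)})\le9$ if $t\ge12\gamma(G)$.
\end{lemma}

\begin{proof}
Let $Z_0,Z_1,\dots$ be the stationary Markov chain with transition matrix $(I+A)/2$. Put $f_0=f$, and let $f_s(u)$ be the barycenter of $f_{s-1}(Z_1)$ given $Z_0=u$. Write $\delta_s=\E\,d(f_s(Z_0),f_{s-1}(Z_1))^2$. By the minimality of the barycenter and reversibility,
$$
\delta_{s+1}\le\E\,d(f_{s-1}(Z_0),f_s(Z_1))^2=\delta_s.
$$
For $0\le j<t$ apply \eqref{eq:bar} to $f_{t-j-1}(Z_{j+1})$ and $z=f(Z_0)$, conditionally on $Z_0,\dots,Z_j$. Summing over $j$ gives
$$
\En_{G^{(t)}}(f)\ge d(f,f_t)^2+\sum_{s=1}^t\delta_s\ge d(f,f_t)^2+t\delta_t .
$$
The chain stays put with probability at least $1/2$, so $d(f_t,f_{t-1})^2\le2\delta_t$. Hence $\frac12\En_G(f_t)\le(1+\sqrt2)^2\delta_t\le6\delta_t$. Now use $\sqrt{\En(f)}\le2d(f,f_t)+\sqrt{\gamma(G)\En_G(f_t)}$.
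\end{proof}

Let $G$ be a $D$-regular graph on $V$ and let $H$ be a $d$-regular graph on $[D]=\{1,\dots,D\}$. Numbering the edges at each vertex turns edge reversal into an involution $\sigma$ of $V\times[D]$. The \emph{balanced replacement product} $G\circ H$ \cite{RVW} is the $2d$-regular graph on $V\times[D]$ that consists of a copy of $H$ on each $\{u\}\times[D]$ and $d$ copies of $\sigma$. It is important for us that the next bound is linear in $\gamma(H)$; compare \cite[Section~8]{MN14}.

\begin{lemma}[Replacement]\label{lem:rep}
We have $\gamma(G\circ H)\le34\gamma(G)\gamma(H)$.
\end{lemma}

\begin{proof}
Write $\En_{G\circ H}(f)=(a+b)/2$, where $a$ and $b$ are the energies of the copies of $H$ and of $\sigma$. Put $g(u)=f(u,i_u)$ with independent uniform $i_u\in[D]$. For uniform $(u,i)$ we have $\E\,d(f(u,i),g(u))^2\le\gamma(H)a$. Therefore $\sqrt{\E\,\En_G(g)}\le2\sqrt{\gamma(H)a}+\sqrt b$, and
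$$
\sqrt{\En(f)}\le2\sqrt{\gamma(H)a}+\sqrt{\gamma(G)\E\,\En_G(g)}\le\sqrt{\gamma(G)\gamma(H)}\,(4\sqrt a+\sqrt b).
$$
Finally, $(4\sqrt a+\sqrt b)^2\le17(a+b)$.
\end{proof}

\begin{lemma}[Resizing]\label{lem:resize}
From a $d$-regular graph $G$ with $N$ vertices and an integer $n\ge dN$ one can construct a $3$-regular graph $G'$ with $n$ vertices such that $\gamma(G')\le400\lceil n/N\rceil^2\gamma(G)$.
\end{lemma}

\begin{proof}
Put $\ell=\lceil n/N\rceil$. Replace each vertex $u$ by a path with $\lfloor n/N\rfloor$ or $\ell$ vertices, so that there are $n$ vertices in total. Attach the edges at $u$ to distinct vertices of its path, and add loops.

Let $g(u)$ be the value of $f$ at the first vertex of the path, and let $S_u$ be the sum of the squared lengths of the images of its edges. Then $d(f(x),g(u))^2\le\ell S_u$ on this path, and $\sum_uS_u\le3n\En_{G'}(f)$. It follows that the mean of $d(f(x),g(u))^2$ over $x$ is at most $3\ell^2\En_{G'}(f)$, and that $\En_G(g)\le27\ell^2\En_{G'}(f)$. Each path has measure at most $2/N$, so $\En(f)\le18\ell^2\En_{G'}(f)+12\En(g)$.
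\end{proof}

Let $P_n$ be the $n$-vertex path, made $3$-regular by loops. The case $N=d=1$ of Lemma~\ref{lem:resize} gives $\gamma(P_n)\le400n^2$. More generally, $\gamma(G)<\infty$ for every connected graph, by the triangle inequality.

\section{An iterative construction of optimal graphs}\label{sec:iter}

Here we prove Theorem~\ref{thm:dich}. None of the graphs that we construct depends on $\X$.

\begin{lemma}[Initial iteration]\label{lem:initial}
To every $d$-regular graph $H$ with $m\ge4d$ vertices, $d\ge2$, one can associate $3$-regular graphs $F_n(H)$ with $n$ vertices, $n\in\N$, such that if $H$ violates \eqref{eq:II} then
$$
\sup_n\gamma(F_n(H))\le\Gamma(H):=1600d^2m^3 .
$$
\end{lemma}

\begin{proof}
Put $t=\lfloor\log m/\log(4d)\rfloor$. Let $K_0$ be one vertex with $2d$ loops. Given the $2d$-regular graph $K_j$, complete $K_j^{(t)}$ to degree $m$, and let $K_{j+1}$ be the replacement product of the result with $H$. Then $K_j$ has $m^j$ vertices.

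If $H$ violates \eqref{eq:II} then $t\ge\gamma(H)/(3c)-1\ge12\cdot612\gamma(H)$. Lemmas~\ref{lem:calc} and~\ref{lem:rep} show by induction that
$$
\gamma(K_j)\le34\cdot2\cdot9\,\gamma(H)=612\gamma(H)\le m.
$$
For $n\ge2d$ apply Lemma~\ref{lem:resize} to $K_j$, where $j$ is maximal with $2dm^j\le n$. For $n<2d$ take $P_n$.
\end{proof}

\begin{lemma}[Main iteration]\label{lem:main}
There are $3$-regular graphs $G_n'$ with $n$ vertices, $n\in\N$, such that $\sup_n\gamma(G'_n)<\infty$ whenever {\rm(II)} fails.
\end{lemma}

\begin{proof}
Enumerate the graphs to which Lemma~\ref{lem:initial} applies as $H_1,H_2,\dots$. Put $t_k=12(k+1)\max_{i\le k}\Gamma(H_i)$ and
$$
U_k(n)=\big(P_n\cup F_n(H_1)\cup\dots\cup F_n(H_k)\big)^{(t_k)} .
$$
This graph is connected, and its degree $D_k$ does not depend on $n$. Put $T=12\cdot34\cdot81$. Given $k\ge2$ and $N\in\N$, define
$$
W_k=U_k(N),\qquad W_j=\big(W_{j+1}\circ U_j(\deg W_{j+1})\big)^{(T)}\quad(j=k-1,\dots,1).
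$$
Then $\deg W_j=(4D_j)^T$ for $j<k$. So $W_1$ has the absolute constant degree $d_*=(4D_1)^T$, and it has $NB_k$ vertices, where $B_k$ depends only on $k$.

Suppose that $H_{k_0}$ violates \eqref{eq:II}, and let $k>k_0$. By Lemmas~\ref{lem:initial} and~\ref{lem:calc}, $\gamma(U_j(n))\le9$ for all $j\ge k_0$ and all $n$. By Lemmas~\ref{lem:rep} and~\ref{lem:calc} and the choice of $T$, it follows that $\gamma(W_j)\le9$ for $k\ge j\ge k_0$. The remaining $k_0-1$ steps use connected graphs $U_j((4D_{j+1})^T)$ that do not depend on $k$ or $N$. The same two lemmas therefore bound $\gamma(W_1)$ independently of $k$ and $N$.

Choose $k=k(n)\to\infty$ so slowly that $d_*B_k\le n$, put $N=\lfloor n/(d_*B_k)\rfloor$, and let $G'_n$ be obtained from $W_1$ by Lemma~\ref{lem:resize}. This loses a factor of at most $1600d_*^2$. For the finitely many remaining $n$ take $P_n$. Every $G'_n$ is connected, so the lemma follows.
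\end{proof}

We may let $k(n)$ grow so slowly that $H_i,t_i,D_i,B_i$ for $i\le k(n)$ are computed, in unary notation, within $\log\log n$ steps. The construction then takes time $n^{O(1)}$.

For the logarithmic bound we use a lamplighter graph. Let $S=\F_2^J$, with standard basis $e_1,\dots,e_J$. The \emph{pointer moves} on $S$ are $s\mapsto s+e_1$, the cyclic shift of the coordinates, and its inverse. Let $\Lambda$ be a finite set and let $S'\subseteq S$. For $B\subseteq S$ and $q:\Lambda^{S'}\to X$, let $\phi_B(q)$ be the distance from $q$ to the maps that do not depend on the coordinates in $B\cap S'$.

\begin{lemma}[Lamplighters]\label{lem:lamp}
Let $f:\Lambda^{S'}\times S\to X$ and put $q_s=f(\cdot,s)$. Suppose that $\E_s\phi_{\{s\}}(q_s)^2\le a^2$, and that $\E_s\,d(q_s,q_{\pi(s)})^2\le a^2$ for each pointer move $\pi$. Then $\En(f)\lesssim2^Ja^2$.
\end{lemma}

\begin{proof}
The map $s\mapsto s+e_i$ is a product of $2i-1$ pointer moves. Hence
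$$
\ell_i:=\big(\E_s\,d(q_s,q_{s+e_i})^2\big)^{1/2}\le(2i-1)a .
$$
Put $B_i(s)=s+\operatorname{span}(e_1,\dots,e_i)$ and $a_i^2=\E_s\phi_{B_i(s)}(q_s)^2$. The set $B_i(s)$ is the disjoint union of $B_{i-1}(s)$ and $B_{i-1}(s+e_i)$. Since $\phi_B$ is $1$-Lipschitz, Lemma~\ref{lem:sub} gives
$$
a_i^2\le a_{i-1}^2+(a_{i-1}+\ell_i)^2\le2(a_{i-1}+\ell_i)^2 .
$$
Therefore $a_J\le2^{J/2}\big(a+\sum_i2^{-(i-1)/2}\ell_i\big)\lesssim2^{J/2}a$. Now $a_J^2=\E_s\Var(q_s)$. Resampling first the lamps and then the pointer, we get $\sqrt{\En(f)}\le2a_J+\sum_i\ell_i\lesssim2^{J/2}a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Take $\Lambda=\F_2$ and $2^{J-1}\le|S'|\le2^J$. The pointer moves, together with the move that flips the lamp at the pointer (a loop if $s\notin S'$), define a $4$-regular graph with $N=2^{|S'|+J}$ vertices. By Lemma~\ref{lem:lamp} its Poincar\'e constant is $O(\log N)$ for all Hadamard spaces. Every power of two $N\ge4$ arises in this way. So Lemma~\ref{lem:resize} gives, for every $n$, a $3$-regular graph $L_n$ with $n$ vertices and $\gamma(L_n)\lesssim\log(2n)$.

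For $n\ge6$ put $N=\lfloor n/6\rfloor$, and let $G_n$ be obtained from $L_N\cup G'_N$ by Lemma~\ref{lem:resize}. For $n<6$ put $G_n=P_n$. Then $\gamma(G_n)\lesssim\log n$ for $n\ge2$, and by Lemma~\ref{lem:main} the failure of (II) implies (I). Clearly (II) excludes (I).
\end{proof}

\section{Construction of the base graph}\label{sec:base}

Here we prove Theorem~\ref{thm:rank}. Fix a finite field $\F$ and an integer $R\ge2$. Let $\mathscr L$ be the set of subspaces of $E=\F^R$, and put
$$
\rho(S,T)=\dim(S+T)-\dim(S\cap T)\qquad(S,T\in\mathscr L).
$$
Let $W$ be a finite dimensional vector space over $\F$. For $f:E\otimes W\to X$ we write $f_S$ and $\Var_S(f)$ for the objects associated with the partition into cosets of $S\otimes W$. The partitions of $S$ and $T$ are complementary in that of $S+T$ whenever $S\cap T=0$. So if $L_1,\dots,L_R$ are independent lines then
\begin{equation}\label{eq:basis}
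\Var(f)\le\sum_{i=1}^R\Var_{L_i}(f).
\end{equation}
Let $L$ be a uniformly random line in $E$, and let $\theta$ be the least constant such that
\begin{equation}\label{eq:theta}
\Var(f)\le\theta R\,\E_L\Var_L(f)
\end{equation}
for all $W$, all $X\in\X$ and all $f:E\otimes W\to X$. Averaging \eqref{eq:basis} shows that $\theta\le1$.

\begin{lemma}[Base graphs from rank one tensors]\label{lem:tensor}
If $\theta<1$ then {\rm(II)} fails.
\end{lemma}

\begin{proof}
Let $H_k$ be the Cayley graph of $E^{\otimes k}$ with one generator $\lambda v_1\otimes\dots\otimes v_k$ for each $\lambda\in\F$ and $v_1,\dots,v_k\in E\smallsetminus\{0\}$. It has $|\F|^{R^k}$ vertices and degree at most $|\F|^{Rk+1}$. Apply \eqref{eq:theta} on $E\otimes E^{\otimes(k-1)}$, then on each coset of $L_1\otimes E\otimes E^{\otimes(k-2)}$, and so on. After $k$ steps the cells are the cosets of the line $L_1\otimes\dots\otimes L_k$, where the $L_i$ are independent uniformly random lines. By \eqref{eq:24},
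$$
\En(f)\le4\Var(f)\le2(\theta R)^k\En_{H_k}(f).
$$
For large $k$ we have $\max\{1,2(\theta R)^k\}<cR^k/(Rk+1)$, so $H_k$ violates \eqref{eq:II}.
\end{proof}

\begin{lemma}[The equality case]\label{lem:equality}
If $\theta=1$ then there is a sequence of maps $f$, from spaces $E\otimes W$ to rescaled members of $\X$, along which $d(f_S,f_T)^2\to\rho(S,T)$ for all $S,T\in\mathscr L$.
\end{lemma}

\begin{proof}
Choose the maps and the scales so that $\E_L\Var_L(f)=1$ and $\Var(f)\to R$. There are finitely many bases, and the right side of \eqref{eq:basis} has average $R$. Hence it tends to $R$ for every basis. Any two lines have a common complement, so $\Var_L(f)\to1$ for every line $L$.

Lemma~\ref{lem:sub} now gives $\Var_S(f)\le\dim S+o(1)$ for every $S$. Applying this also to a complement of $S$, we get $\Var_S(f)\to\dim S$. Thus for $S\subseteq M$, by \eqref{eq:pyth} and by the remainder term in Lemma~\ref{lem:sub},
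\begin{equation}\label{eq:nested}
d(f_S,f_M)^2\le\dim(M/S)+o(1),\qquad\Var_M(f_S)\to\dim(M/S).
\end{equation}

Let $S,T$ be arbitrary, and put $I=S\cap T$ and $M=S+T$. The map $M\to M/S\times M/T$ is onto, so $f_S$ and $f_T$ are independent on each coset of $M\otimes W$. By \eqref{eq:indep} and \eqref{eq:nested},
\begin{equation}\label{eq:lower}
d(f_S,f_T)^2\ge\Var_M(f_S)+\Var_M(f_T)=\rho(S,T)-o(1).
\end{equation}
On the other hand, \eqref{eq:quad} for $f_I,f_S,f_M,f_T$ and \eqref{eq:nested} give
$$
d(f_S,f_T)^2+d(f_I,f_M)^2\le2\rho(S,T)+o(1).
$$
Since $\rho(I,M)=\rho(S,T)$, it remains to apply \eqref{eq:lower} to the pair $I,M$.
\end{proof}

Lemma~\ref{lem:equality} embeds $(\mathscr L,\sqrt\rho)$ into a power of a member of $\X$. The next lemma allows us to pass to a single factor.

\begin{lemma}[Rigidity of the summands]\label{lem:rigid}
Suppose that $\rho=D_1+\dots+D_k$, where each $\sqrt{D_j}$ is a semimetric on $\mathscr L$ that satisfies \eqref{eq:quad}. Then there are $\alpha_j,\beta_j\in\mathbb R$ with
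$$
D_j(S,T)=\alpha_j\rho(S,T)+\beta_j(\dim S-\dim T)^2 .
$$
\end{lemma}

\begin{proof}
Write $D=D_j$. Call a quadruple a parallelogram if the two ends of \eqref{eq:quad} are equal for $\sqrt\rho$. They are then equal for $\sqrt D$ as well. The middle term of \eqref{eq:quad}, and its cyclic shift, show that $D$ takes equal values on opposite sides of a parallelogram.

The quadruple $(S\cap T,S,S+T,T)$ is always a parallelogram. Hence $D(T,S\oplus T)=D(0,S)$. Two subspaces of equal dimension have a common complement, so $D(0,S)=\psi(\dim S)$ for some function $\psi$ with $\psi(0)=0$. The same parallelogram now gives
\begin{equation}\label{eq:psi}
D(S,T)=2\psi(a)+2\psi(b)-\psi(a+b),
\end{equation}
where $a=\dim(S/S\cap T)$ and $b=\dim(T/S\cap T)$.

Take independent subspaces $A,B,C$ of dimensions $a,1,1$, where $0\le a\le R-2$. Then $(A,A+C,B+C,B)$ is a parallelogram, so
$$
D(A,B+C)+D(A+C,B)=2\psi(1)+2D(A,B).
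$$
By \eqref{eq:psi} this says that $\psi(a+2)-2\psi(a+1)+\psi(a)=\psi(2)-2\psi(1)$. Hence $\psi(a)=\alpha a+\beta a^2$ for $0\le a\le R$, and \eqref{eq:psi} becomes $D(S,T)=\alpha(a+b)+\beta(a-b)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $\X$ be the class of all Hadamard spaces into which $\mathsf R_r(\F)$ does not embed with distortion at most $1+\e$, and take $R=2r$. By Theorem~\ref{thm:dich} and Lemma~\ref{lem:tensor} it suffices to show that $\theta<1$. Suppose that $\theta=1$.

Let $\mathscr C$ be the closure of the set of kernels $\lambda\,d(g(S),g(T))^2$ on $\mathscr L$, where $\lambda\ge0$ and $g$ maps $\mathscr L$ to a member of $\X$. This is a closed cone in a finite dimensional nonnegative orthant. It has a compact base, so its convex hull is closed. The kernel $d(f_S,f_T)^2$ is the average of the kernels $d(f_S(\omega),f_T(\omega))^2$. Hence Lemma~\ref{lem:equality} gives $\rho=D_1+\dots+D_k$ with $D_j\in\mathscr C$.

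By Lemma~\ref{lem:rigid}, the restriction of $D_j$ to the $r$-dimensional subspaces equals $\alpha_j\rho$, and some $\alpha_j$ is positive. The graphs of two $r\times r$ matrices $M,M'$ are $r$-dimensional subspaces of $\F^{2r}$ on which $\rho$ takes the value $2\operatorname{rank}(M-M')$. So $\mathsf R_r(\F)$ embeds into members of $\X$ with distortion arbitrarily close to $1$, a contradiction.
\end{proof}

\section{Poincar\'e inequalities and entropy}\label{sec:entropy}

In this section we assume (II) and prove Theorem~\ref{thm:entropy}. The first step extends Lemma~\ref{lem:tensor} from cosets to general partitions.

Call a partition $\cP$ \emph{uniform} if all of its cells that are not singletons have the same size. Its \emph{width} $w(\cP)$ is the logarithm of the largest size of a cell. A \emph{scheme} on a finite set $\Omega$ is a list of uniform partitions $\cP_1,\dots,\cP_m$ and weights $c_i\ge0$ such that
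$$
\Var(f)\le\sum_{i=1}^mc_i\Var_{\cP_i}(f)
$$
for all $X\in\X$ and $f:\Omega\to X$. Its \emph{size} is $m+\sum_ic_i$ and its \emph{cost} is $\sum_ic_iw(\cP_i)$. Schemes can be composed: one applies a second scheme inside all the nontrivial cells of $\cP_i$, and multiplies the weights. Below, $\Omega_n$ denotes finite sets such that $\frac1n\log|\Omega_n|$ has a finite positive limit.

\begin{lemma}[Arbitrary cardinalities]\label{lem:sizes}
Suppose that $\Omega_n$ carries a scheme $(c_i,\cP_i)_i$ for each large $n$, and fix an integer $K\ge12$. For each large $M$ there are $n$ with $\log|\Omega_n|=(1+o(1))\log M$ and a scheme on $[M]$ that consists of $K$ partitions of width $w(\cP_i)$ and weight $c_i/(K-6)$ for each $i$, and $K$ partitions of width $o(\log M)$ and weight $1/(K-6)$.
\end{lemma}

\begin{proof}
Let $n$ be maximal with $|\Omega_n|\le M/K$, and put $R=\lfloor M/|\Omega_n|\rfloor$. Then $\log R=o(\log M)$. Choose $A_1,\dots,A_K\subseteq[M]$ of size $R|\Omega_n|$ with pairwise disjoint complements.

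Let $b$ and $b_j$ be the barycenters of $f$ on $[M]$ and on $A_j$, and put $v_j=\frac1M\sum_{x\in A_j}d(f(x),b_j)^2$. By \eqref{eq:bar} we have $d(b,b_j)^2\le2\Var(f)$, so
$$
\Var(f)\le\frac1M\sum_{x\in[M]}d(f(x),b_j)^2\le v_j+\frac2M\sum_{x\notin A_j}d(f(x),b)^2+\frac4K\Var(f).
$$
Summing over $j$ gives $(K-6)\Var(f)\le\sum_jv_j$. Identify $A_j$ with $\Omega_n\times[R]$, bound $v_j$ by Lemma~\ref{lem:sub} and the given scheme, and extend the resulting partitions to $[M]$ by singletons.
\end{proof}

\begin{proposition}[No saving over entropy]\label{prop:nosaving}
If $\Omega_n$ carries schemes of bounded size for all large $n$, then the upper limit of their cost divided by $\log|\Omega_n|$ is at least $1$.
\end{proposition}

\begin{proof}
Otherwise Lemma~\ref{lem:sizes}, with $K$ large, gives $\vartheta<1$ and schemes of bounded size on every $[M]$ with cost at most $\vartheta\log M+O(1)$. Composing $k$ times gives schemes of size $O_k(1)$ and cost at most $\vartheta^k\log M+O_k(1)$. So for $\delta=c/100$ there is $s\ge1$ such that every large $[M]$ has a scheme $(c_i,\cP_i)_i$ of size at most $s$ and cost at most $\delta\log M$.

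Put $w=(\delta/s)\log M$. For each $i$ with $w(\cP_i)>w$ put $k_i=\lceil w(\cP_i)/w\rceil$; these integers are bounded independently of $M$. By Lemma~\ref{lem:sub}, the set $[2^n]^{k_i}$ has a scheme with $k_i$ partitions of weight $1$ and width $n\log2$. Transfer it to the cells of $\cP_i$ by Lemma~\ref{lem:sizes} with $K=12$, and compose. For large $M$ we obtain a scheme $(c_j',\cP_j')_{j\le m'}$ in which $m'$ is bounded, all widths are at most $2w$, and
$$
\sum_jc_j'\le\sum_i2c_i\Big(\frac{w(\cP_i)}w+2\Big)\le6s .
$$

Put a complete graph with loops on each cell of $\cP'_j$ and complete it to degree $\lceil e^{2w}\rceil$. By \eqref{eq:24}, the energy of $f$ on the resulting graph is at least $\Var_{\cP'_j}(f)$. Let $H$ be the union over $j$ of $\lceil m'c'_j\rceil$ copies of this graph. Then $\gamma(H)\le4(6s+1)\le28s$, and $\log\deg H\le3w$ for large $M$. Now \eqref{eq:II} gives $28s\ge cs/(3\delta)>33s$, a contradiction.
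\end{proof}

\begin{corollary}\label{cor:model}
Let $\cP_1,\dots,\cP_m$ be uniform partitions of $\Omega_n$, with $m$ fixed, such that $w(\cP_i)/\log|\Omega_n|\to\beta_i$. For every $\e>0$ and infinitely many $n$ there is a map $f$ from $\Omega_n$ to a member of $\widetilde\X$ with $\Var(f)=1$ and $\Var_{\cP_i}(f)\le\beta_i+\e$ for all $i$.
\end{corollary}

\begin{proof}
Variances add over the factors of a product. So the vectors $(\Var_{\cP_i}(f))_i$, for such maps with $\Var(f)=1$, form a convex set. If it misses $\prod_i(-\infty,\beta_i+\e]$, then a separating hyperplane gives a scheme with $\sum_ic_i(\beta_i+\e)=1$. Then $\sum_ic_i\le1/\e$ and, since $\beta_i\le1$, also $\sum_ic_i\beta_i\le1/(1+\e)$. By Proposition~\ref{prop:nosaving} this cannot happen for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
We use the method of types and random binning; see \cite{CK}. By continuity we may assume that the joint law of $\xi_1,\dots,\xi_m$ has rational probabilities with common denominator $N$, and that its entropy $a$ is positive. Let $\Omega_n$ be the set of sequences of length $nN$ with exactly this empirical law.

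For a sequence of partitions $\cP$ of $\Omega_n$, write $\mathsf H(\cP)$ for the limit of $\frac1{nN}\log(\text{number of cells})$. If $\zeta$ is one of the variables or a pair of them, the $\zeta$-component of a sequence defines a partition $\cP_\zeta$ into cells of equal size. By Stirling's formula it has $\exp(nN\mathsf H(\zeta)-O(\log n))$ cells, so $\mathsf H(\cP_\zeta)=\mathsf H(\zeta)$.

For each ordered pair $\xi,\eta$ of the variables with $h=\mathsf H(\eta|\xi)>0$ we construct one more partition $\cQ=\cQ_{\xi,\eta}$. The number of cells of $\cP_\eta$ has no prime factor larger than $nN$. So it has a divisor $K_n$ with
$$
e^{hnN-\sqrt n}/(nN)\le K_n\le e^{hnN-\sqrt n}.
$$
Divide the cells of $\cP_\eta$ at random into $K_n$ groups of equal size, and merge each group to obtain $\cQ$. Each cell of $\cP_\xi$ meets $\exp(hnN-O(\log n))$ cells of $\cP_\eta$, in sets of equal size. The number of those in a given group is hypergeometric, with mean at least $e^{\sqrt n/2}$. By Chernoff's bound and a union bound over $e^{O(n)}$ events, we can fix $\cQ$ so that the joint law of the cells of $\cP_\xi$ and $\cQ$ containing a random point is at least $1-o(1)$ times the product of its marginals. Note that $\mathsf H(\cQ)=h$.

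Each partition $\cP$ constructed so far has cells of equal size, so it has a complementary partition in $\{\Omega_n\}$. Apply Corollary~\ref{cor:model} to all of these partitions and their complements, with $\e\to0$, and rescale so that $\Var(f)=a$. Along a subsequence, Lemma~\ref{lem:sub} then forces
$$
\Var_\cP(f)\to a-\mathsf H(\cP),\qquad\Var(f_\cP)\to\mathsf H(\cP).
$$
By \eqref{eq:pyth}, whenever $\cP$ refines $\cR$ (which may be the trivial partition),
\begin{equation}\label{eq:chain}
d(f_\cP,f_\cR)^2\le\mathsf H(\cP)-\mathsf H(\cR)+o(1).
\end{equation}

Put $x_\zeta=f_{\cP_\zeta}$. These points lie in a member of $\widetilde\X$. The triangle inequality through $x_{(\xi,\eta)}$ and \eqref{eq:chain} give the required upper bound on $d(x_\xi,x_\eta)$.

For the lower bound let $o$ be the constant map equal to the barycenter of $f$. By \eqref{eq:indep} and the choice of $\cQ$ we have $d(x_\xi,f_\cQ)^2\ge\mathsf H(\xi)+h-o(1)$. Also $d(x_\eta,o)^2\ge\Var(x_\eta)=\mathsf H(\eta)-o(1)$. Now \eqref{eq:quad} for $x_\xi,x_\eta,f_\cQ,o$ and \eqref{eq:chain} give
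$$
\mathsf H(\xi)+h+\mathsf H(\eta)\le d(x_\xi,x_\eta)^2+(\mathsf H(\eta)-h)+h+\mathsf H(\xi)+o(1).
$$
Thus $d(x_\xi,x_\eta)^2\ge h-o(1)$.
\end{proof}

\section{Proper actions of residually finite groups}\label{sec:groups}

Let $Q$ be a finite group with a symmetric generating multiset $\Sigma$. For $f:Q\to X$ and $b\in Q$ put $\ell_f(b)^2=\E_x\,d(f(x),f(xb))^2$. Thus $\ell_f(b)$ is the displacement of $f$ under the isometric action of $Q$ by right translations.

\begin{lemma}\label{lem:groups}
Assume {\rm(II)}. Let $h\in\N$, and let $\nu$ be a probability measure on $Q$ whose atoms have mass at most $4^{-h}/8$. Suppose that $K\ge1$ and that
\begin{equation}\label{eq:nu}
\int\ell_f(b)^2\,d\nu(b)\le K\,\E_{\sigma\in\Sigma}\ell_f(\sigma)^2
\end{equation}
for all $X\in\X$ and $f:Q\to X$. Then $K\ge\kappa h$, where $\kappa>0$ depends only on $|\Sigma|$.
\end{lemma}

\begin{proof}
Put $\Lambda=\F_2^h$. Given $\chi:Q\to\Lambda$, call $x\in Q$ good if $\nu\{b:\chi(xb)=y\}\ge2^{-h-1}$ for every $y\in\Lambda$. For a uniformly random $\chi$, Chebyshev's inequality and a union bound over $y$ show that each $x$ is good with probability at least $1/2$. Fix $\chi$ for which at least half of the points are good.

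Put $S=\F_2^J$ and define a $(|\Sigma|+4)$-regular graph $H$ on $Q\times\Lambda^S\times S$. Its edges are the moves $x\mapsto x\sigma$, the pointer moves, and the \emph{toggle}, which adds $\chi(x)$ to the lamp at the pointer. Let $f$ be a map on this graph and put $a^2=(|\Sigma|+4)\En_H(f)$. Each move has mean square displacement at most $a^2$.

Choose $b$ according to $\nu$. Toggle, multiply $x$ by $b$, toggle again, and multiply $x$ by $b^{-1}$. The effect is to add $\chi(x)+\chi(xb)$ to the lamp at the pointer. By \eqref{eq:nu}, the mean square displacement of this operation is at most $(2+2\sqrt K)^2a^2\le16Ka^2$. When $x$ is good, the law of the added element is at least half of the uniform law.

By averaging and \eqref{eq:24}, there is therefore a good $x$ for which $f(x,\cdot,\cdot)$ satisfies the hypotheses of Lemma~\ref{lem:lamp} with $O(Ka^2)$ in place of $a^2$. So $\En(f(x,\cdot,\cdot))\lesssim2^JKa^2$. For every $x'\in Q$, a path in the Cayley graph gives $d(f(x,\cdot,\cdot),f(x',\cdot,\cdot))^2\le|Q|^3a^2$. Hence
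$$
\gamma(H)\lesssim(|\Sigma|+4)\big(2^JK+|Q|^3\big).
$$
The graph $H$ has at least $2^{h2^J}$ vertices. Apply \eqref{eq:II} and let $J\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $\X$ be the class of all Hadamard spaces. By Theorem~\ref{thm:dich} we may assume (II). Let $\Delta$ be an infinite residually finite group with a finite symmetric generating set $\Sigma$. Fix $h\ge2/\kappa$, and let $Q$ be a finite quotient of $\Delta$ with at least $8\cdot4^h$ elements.

By Lemma~\ref{lem:groups}, for every $\nu$ as in that lemma there is a map $f$ to a Hadamard space with $\E_\sigma\ell_f(\sigma)^2=1$ and $\int\ell_f^2\,d\nu>\kappa h/2$. The functions $\ell_f^2$ with this normalization form a bounded convex set, and the measures $\nu$ form a compact convex set. By the minimax theorem, a single such $f$ has $\int\ell_f^2\,d\nu\ge\kappa h/3$ for all these $\nu$. Hence fewer than $8\cdot4^h$ elements $b\in Q$ satisfy $\ell_f(b)^2<\kappa h/3$.

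Take a pointed ultralimit of these actions, along quotients into which each finite subset of $\Delta$ eventually injects. This is an action of $\Delta$ on a pointed Hadamard space. Its displacement function $\ell_h$ satisfies $\ell_h(\sigma)^2\le|\Sigma|$ for $\sigma\in\Sigma$, and $\ell_h^2\ge\kappa h/3$ outside a finite set.

Finally, take the pointed $\ell_2$-product of these actions for $h=4^j$ over all large $j$, with the $j$th squared metric multiplied by $2^{-j}$. Its squared displacement function $\sum_j2^{-j}\ell_{4^j}^2$ is finite on $\Sigma$, and hence on $\Delta$. For each large $j$ it is at least $\kappa2^j/3$ outside a finite set, so the action is proper.
\end{proof}

\end{document}
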